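\documentclass[11pt]{article}
\usepackage[margin=1in,letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}

\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Select}{\textsc{Select}}
\newcommand{\Peel}{\textsc{Peel}}

\title{Optimal Distributed Ruling Sets for Trees\\ and a Separation in General Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}
A $\beta$-ruling set is an independent set that lies within distance $\beta$ of every node. We determine the randomized LOCAL complexity of $2$-ruling sets on trees. Our algorithm takes $O(\log\log n/\log\log\log n)$ rounds, which matches the lower bound of Balliu, Brandt, Kuhn and Olivetti [STOC'22] and improves the $O(\log\log n)$ bound of Baumecker, Maus and Uitto. It works on all graphs of bounded arboricity. Second, we prove that no comparable algorithm exists for general graphs, where $2$-ruling sets require $\Omega((\log n/\log\log n)^{1/5})$ rounds. Third, we show that two more hops remove this obstacle: in every graph, a $4$-ruling set can be found in $\widetilde O(\log^{5/3}\log n)$ rounds. The two results for general graphs improve exponentially on the previous lower and upper bounds.

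\tableofcontents

\section{Introduction}

An independent set $S$ of a graph $G=(V,E)$ is a \emph{$\beta$-ruling set} if no node is more than $\beta$ hops away from $S$. The case $\beta=1$ is the maximal independent set (MIS) problem. It requires $\log^{\Omega(1)}n$ rounds of communication, even on trees~\cite{KMW16,BGKO22}.

Baumecker, Maus and Uitto~\cite{BMU25} showed that on trees one extra hop makes the problem exponentially easier: a $2$-ruling set can be computed in $O(\log\log n)$ rounds. Together with Latypov, they recently extended this bound to graphs of arboricity $O(\log\log n)$~\cite{BLMU26}. The best lower bound is $\Omega(\log\log n/\log\log\log n)$, and it holds on trees~\cite{BBKO22}. This leaves two questions. What is the exact complexity on trees? And does a double-logarithmic runtime need a sparse graph at all? We answer both.

\subsection{Our Contributions}

We work in the LOCAL model~\cite{Lin92}. The $n$ nodes of the input graph have distinct $O(\log n)$-bit identifiers and private random bits. In each synchronous round, every node may send an arbitrarily long message to each neighbor. Nodes know $n$ and, where relevant, a bound on the arboricity. Our main result closes the gap on trees.

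\begin{theorem}\label{thm:trees}
On trees, and more generally on graphs of constant arboricity, a $2$-ruling set can be computed w.h.p.\ in $O(\log\log n/\log\log\log n)$ rounds.
\end{theorem}

By~\cite{BBKO22}, this runtime is optimal. It was previously known for trees whose maximum degree $\Delta$ satisfies $\log\log\Delta=O(\log\log n/\log\log\log n)$~\cite{BMU25}. Our method also gives the optimal dependence on $\beta$.

\begin{corollary}\label{cor:beta}
Fix $\varepsilon>0$. For $2\le\beta\le(\log\log n)^{1/2-\varepsilon}$, the randomized complexity of $\beta$-ruling sets on trees, and on graphs of constant arboricity, is $\Theta\big(\frac{\log\log n}{\beta\log\log\log n}\big)$.
\end{corollary}

One would like to drop the assumption on the graph from Theorem~\ref{thm:trees}, even at the price of $\poly(\log\log n)$ rounds. This is impossible.

\begin{theorem}\label{thm:lower}
Every randomized algorithm that computes a $2$-ruling set with probability at least $1/2$ on all $n$-node graphs of maximum degree at most $\Delta$ needs
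\[
\Omega\left(\min\left\{\Big(\frac{\log\Delta}{\log\log\Delta}\Big)^{1/4},\ \Big(\frac{\log n}{\log\log n}\Big)^{1/5}\right\}\right)
\]
rounds.
\end{theorem}

Since $O(\sqrt{\log n})$ rounds suffice~\cite{BKP14,Gha16}, the complexity on general graphs is $\log^{\Theta(1)}n$. This removes the exponential gap pointed out in~\cite{BLMU26}. The known upper bound for any constant $\beta$ is $O(\log^{1/\beta}n)$, so one might expect Theorem~\ref{thm:lower} to extend to every constant $\beta$. It does not.

\begin{theorem}\label{thm:general}
In every graph, a $4$-ruling set can be computed w.h.p.\ in $\widetilde O(\log^{5/3}\log n)$ rounds.
\end{theorem}

We know of no earlier $\log^{o(1)}n$-round algorithm with constant $\beta$ for general graphs. On such graphs we leave open the case $\beta=3$ and the exact exponent for $\beta=2$.

\subsection{Technical Overview}

The algorithms of~\cite{BMU25,BLMU26} lower the maximum degree from $\Delta$ to $\Delta^{3/4}$ in a constant number of rounds. A node of large degree has either many neighbors of small degree or a large $2$-hop neighborhood, and in both cases a Luby-type step~\cite{Lub86,ABI86} covers it. We keep this principle, but we cannot afford to apply it $\log\log\Delta$ times in a row.

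\paragraph{Fewer levels, solved in parallel.}
We use degree thresholds $\Delta,\Delta^{1/K},\Delta^{1/K^2},\dots$, so there are only $m\approx\log\log\Delta/\log K$ levels. One level can be solved by $O(K)$ Luby-type steps with geometrically increasing probabilities. Solving the levels in turn would cost $O(mK)$ rounds. We overlap them and pay $O(m+K)$, which gives Theorem~\ref{thm:trees} for $K\approx\sqrt{\log\log n}$.

\paragraph{Main challenge: conflicts between levels.}
Two levels that run simultaneously may select adjacent nodes. However, all but the last three steps of a level use very small probabilities. We toss the coins of these steps in advance, and later levels avoid the neighborhood of every node that has tossed heads. Each node loses at most half of its useful neighbors in this way. Only the last three steps of each level are run sequentially.

\paragraph{General graphs: the algorithm.}
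Sampling turns a dominating set of degree $d$ into one of degree about $\sqrt d$, at the cost of one hop of domination distance~\cite{GV07}. We regain this hop in every iteration. A Luby-type step removes the nodes that are close to many members of the sparser set. The other nodes form clusters around these members, and each cluster picks a well-separated subset of itself. The union of these subsets has small degree and dominates at distance $2$ again.

\paragraph{General graphs: the lower bound.}
The argument of Kuhn, Moscibroda and Wattenhofer~\cite{KMW16} can be read as a padding procedure. New neighbors make all old nodes look alike for one more round, and gadgets ensure that the new neighbors are rarely selected. For $2$-ruling sets, the new neighbors must rarely even be \emph{adjacent} to a selected node, so our gadgets are themselves hard MIS instances. One gadget per neighbor would raise the degree to a power in every step. Instead, we arrange nodes in nested cliques and let a whole clique share a gadget. Then $\log\Delta$ grows only additively.

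\subsection{Related Work}

\paragraph{Lower bounds.}
Round elimination was first applied to ruling sets in~\cite{BBO20}. The strongest bound obtained in this way is~\cite[Theorem~1.5]{BBKO22}: on trees of maximum degree $\Delta$, randomized algorithms need
\begin{equation}\label{eq:bbko}
\Omega\big(\min\{\tau,\log_\Delta\log n\}-\beta\big)
\end{equation}
rounds, where $\tau$ is the largest integer with $\binom{\tau+\beta}{\beta}<\Delta$. For MIS, Khoury and Schild~\cite{KS26} recently proved an $\Omega(\log n/\log\log n)$ bound. Like ours, their instances consist of large cliques in a tree-like arrangement. They join the cliques by random bipartite graphs and argue with entropy, whereas we use indistinguishability as in~\cite{KMW16}.

\paragraph{Randomized algorithms.}
Geometrically increasing sampling probabilities were used for ruling sets by Kothapalli and Pemmaraju~\cite{KP12}. They lead to $\beta$-ruling sets in $O(\beta\log^{1/\beta}\Delta)+\poly(\log\log n)$ rounds in general graphs~\cite{BKP14,BEPS16,Gha16}. For arboricity $\alpha$, a $2$-ruling set can be found in $\widetilde O(\log^{5/8}\alpha+\log^{5/3}\log n)$ rounds~\cite{BLMU26}. Theorem~\ref{thm:lower} shows that some power of $\log\alpha$ is needed in such a bound. An $O(\log\log n)$-ruling set takes $O(\log\log n)$ rounds~\cite{GV07,SEW13}. Flin et al.~\cite[Lemma~2.1]{FGHMN26} refine it to a $2$-ruling set in $\poly(\log k,\log\log n)$ rounds, provided that no ball of radius $4$ contains more than $k$ independent nodes.

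\paragraph{Deterministic algorithms.}
Barenboim and Elkin~\cite{BE10} compute an MIS in $O(\log n/\log\log n)$ rounds for bounded arboricity, and our clean-up phase follows their method. In general graphs, an MIS takes $\widetilde O(\log^{5/3}n)$ rounds~\cite{GG24}.

\section{Preliminaries \& Notation}

For $A\subseteq V$, the set $N[A]$ consists of $A$ and all neighbors of nodes in $A$. The number of neighbors of $v$ in $A$ is $\deg_A(v)$. A set $S$ \emph{covers} the nodes within distance $2$ of $S$. In particular, it covers every node that has a neighbor in $N[S]$. If $G$ has arboricity at most $\alpha\ge1$, then $G[A]$ has at most $\alpha|A|$ edges for every $A$.

Logarithms are to base $2$, and $\widetilde O(f)$ means $f\cdot\poly(\log f)$. We assume that $n$ is sufficiently large. W.h.p.\ means with probability at least $1-n^{-c}$ for an arbitrary fixed $c\ge1$. We put
\[
\ell=\lceil(c+2)\ln n\rceil,
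\]
so that w.h.p.\ none of $O(n\log n)$ given events of probability at most $e^{-\ell}$ occurs. We use the following Chernoff bound. If $Z$ is a sum of independent $[0,1]$-valued variables, then
\begin{equation}\label{eq:chernoff}
\mathbb P[Z\ge R]\le2^{-R}\qquad\text{for all }R\ge6\,\mathbb E[Z].
\end{equation}

Both of our algorithms use the following $O(1)$-round procedure $\Select(X,d)$, where $d\ge1$. Each node of $X$ tosses a coin that shows heads with probability $1/(2d)$. The procedure returns the nodes that have heads and have no neighbor in $X$ with heads. These nodes form an independent set. The next lemma needs no assumption on short cycles.

\begin{lemma}\label{lem:hit}
Let $G[X]$ have maximum degree at most $d$, and fix $A\subseteq X$. Then $\Select(X,d)$ returns no node of $A$ with probability at most $\exp(-|A|/(10d))$.
\end{lemma}

\begin{proof}
Let $p=1/(2d)$. We work in $G[X]$ and reveal the coins one by one. Call a node of $A$ \emph{fresh} if its coin is unrevealed and no neighbor has revealed heads. We show by induction on the number $a$ of fresh nodes that the conditional probability of returning no node of $A$ is at most $e^{-pa/5}$. This is trivial for $a=0$.

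Otherwise, reveal the coin of a fresh node $x$. If it shows tails, $a$ drops by one. If it shows heads, reveal the unrevealed coins of the neighbors of $x$ until some neighbor $z$ has heads. Such a $z$ exists with probability at most $dp=1/2$, and if there is none, then $x$ is returned. If $z$ exists, only neighbors of $x$ or $z$ stop being fresh, so $a$ drops by at most $2d$. The probability in question is therefore at most
\[
e^{-pa/5}\Big((1-p)e^{p/5}+\frac p2\,e^{1/5}\Big)\le e^{-pa/5}\Big(1-\frac{3p}4+\frac{5p}8\Big)\le e^{-pa/5},
\]
where we used $e^{y/5}\le1+y/4$ for $y\in[0,1]$. Initially $a=|A|$.
\end{proof}

\section{Ruling Sets in Trees and Sparse Graphs}

Here we prove Theorem~\ref{thm:trees} and Corollary~\ref{cor:beta}. Throughout the section, $G$ has arboricity at most $\alpha$. The new ingredient is the following lemma, which holds for every $\alpha$.

\begin{lemma}[Degree-drop Lemma]\label{lem:drop}
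Let $k,K,m$ be positive integers with $k\ge80\alpha\ell$ and $2\le K\le k/12$. Suppose that $G$ has maximum degree at most $k^{3K^m}$. In $O(m+K)$ rounds one can compute an independent set $S$ such that, w.h.p., the nodes not covered by $S$ induce a graph of maximum degree at most $k^3$.
\end{lemma}

We prove it in Section~\ref{sec:drop}. Section~\ref{sec:clean} handles the remaining graph, and Section~\ref{sec:proofs} sets the parameters.

\subsection{Degree Drop}\label{sec:drop}

\subsubsection{Local success probability of one level}

One level consists of repeated calls to the following procedure, which updates a working set $X$ and an independent set $S$ in place.

\begin{algorithm}[H]
\caption{One step of a level}
\begin{algorithmic}[1]
\Procedure{Peel}{$X,S,f,s$}
\State $X\gets X\setminus N[S]$
\State $S\gets S\cup\Select(X,f^s)$
\State $X\gets\{x\in X:\deg_X(x)\le f^{s-1}\}$
\EndProcedure
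\end{algorithmic}
\end{algorithm}

The set $S$ stays independent, and after the call $G[X]$ has maximum degree at most $f^{s-1}$. We refer to this call as \emph{step $s$}.

\begin{lemma}\label{lem:peel}
Let $f\ge1$, and let $G[X]$ have maximum degree at most $f^r$. Execute $\Peel(X,S,f,s)$ for $s=r,r-1,\dots,1$. Between steps, $S$ may be enlarged in any way that does not depend on the coins of later steps. Then a node $v$ with at least $a$ neighbors in the initial set $X$ ends up uncovered with probability at most $\exp(-a/(20\alpha rf))$.
\end{lemma}

\begin{proof}
Let $X^s$ be the set passed to $\Select$ in step $s$. For $s\ge2$, let $U^s$ consist of the neighbors $u\in X^s$ of $v$ with $\deg_{X^s}(u)>f^{s-1}$. Let $U^1$ consist of all neighbors of $v$ in $X^1$. Put $A^s=N[U^s]\cap X^s$. These sets are determined before the coins of step $s$ are used, and any node of $A^s$ that joins $S$ covers $v$. We have
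\[
|A^s|\ge|U^s|f^{s-1}/(2\alpha).
\]
For $s\ge2$ this holds because $G[A^s]$ has at least $|U^s|f^{s-1}/2$ edges, and for $s=1$ because $A^1\supseteq U^1$.

If $v$ ends up uncovered, then none of its neighbors is ever deleted for lying in $N[S]$. Hence $\sum_s|U^s|\ge a$, and some step has $|U^s|\ge a/r$. Condition on the history up to the first such step. By Lemma~\ref{lem:hit}, this step selects no node of $A^s$ with probability at most $\exp(-|A^s|/(10f^s))\le\exp(-a/(20\alpha rf))$.
\end{proof}

\subsubsection{Running all levels at once}

For $0\le j\le m$ let $f_j=k^{K^{m-j}}$. Then $f_m=k$ and $f_{j-1}=f_j^K$, and $G$ has maximum degree at most $f_0^3$. Algorithm~\ref{alg:drop} is the procedure behind Lemma~\ref{lem:drop}.

\begin{algorithm}[H]
\caption{Degree drop}\label{alg:drop}
\begin{algorithmic}[1]
\Statex \textbf{Stage 1: form the levels}
\State $V_0\gets V$, \ $S_0\gets\emptyset$
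\For{$j=1,\dots,m$}
\State $L_j\gets\{v\in V_{j-1}:\deg_{V_{j-1}}(v)\le f_j^3\}$
\State $Q_j\gets\{v\in V_{j-1}:\deg_{L_j}(v)<k\}$
\State $S_0\gets S_0\cup\Select(L_j,f_j^3)$
\State $V_j\gets L_j\setminus N[S_0]$
\EndFor
\Statex \textbf{Stage 2: early steps}
\For{$j=1,\dots,m$ \textbf{in parallel}}
\State for $s=3K,\dots,4$, each node of $Q_j$ tosses a coin with heads probability $1/(2f_j^s)$
\State $M_j\gets$ the nodes of $Q_j$ for which at least one of these coins shows heads
\State $X_j\gets Q_j\setminus N[M_1\cup\dots\cup M_{j-1}]$, \ $S_j\gets S_0$
\State for $s=3K,\dots,4$, call $\Peel(X_j,S_j,f_j,s)$ with the coins tossed above
\EndFor
\Statex \textbf{Stage 3: late steps}
\State $S\gets S_1\cup\dots\cup S_m$
\For{$j=1,\dots,m$}
\State for $s=3,2,1$, call $\Peel(X_j,S,f_j,s)$ with new coins
\EndFor
\State \Return $S$
\end{algorithmic}
\end{algorithm}

A node may belong to several sets $Q_j$, and it then uses independent coins for each. We have $V_0\supseteq L_1\supseteq V_1\supseteq L_2\supseteq\cdots$, and $G[L_j]$ has maximum degree at most $f_j^3$. Call a node \emph{heavy at level $j$} if it lies in $V_{j-1}\setminus L_j$. The next two lemmas show that such a node is covered in Stage~1 or has many neighbors in the initial set $X_j$.

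\begin{lemma}\label{lem:stage1}
Condition on the first $j-1$ iterations of Stage~1. Let $v$ be heavy at level $j$, and suppose that $\deg_{Q_j}(v)<f_j^3/2$. Then iteration $j$ covers $v$ with probability at least $1-e^{-\ell}$.
\end{lemma}

\begin{proof}
The set $U$ of neighbors of $v$ in $V_{j-1}\setminus Q_j$ has size at least $f_j^3/2$. Let $A$ be the set of nodes of $L_j$ that have a neighbor in $U$. Every node of $U$ has at least $k$ neighbors in $A$. Counting the edges of $G[U\cup A]$ gives $k|U|/2\le\alpha(|U|+|A|)$, so
\[
|A|\ge\frac{k|U|}{4\alpha}\ge10\,\ell f_j^3.
\]
All of $A$ is within distance $2$ of $v$. The claim follows from Lemma~\ref{lem:hit}.
\end{proof}

\begin{lemma}\label{lem:stage2}
Condition on Stage~1, and fix $U\subseteq Q_j$ with $|U|\ge f_j^3/2$. With probability at least $1-e^{-\ell}$, at least half of $U$ lies outside $N[M_1\cup\dots\cup M_{j-1}]$.
\end{lemma}

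\begin{proof}
For $i<j$ and $z\in Q_i$, let $w_{i,z}=|N[\{z\}]\cap U|$. Since $U\subseteq L_i$, the definition of $Q_i$ gives $w_{i,z}\le k$, and the definition of $L_i$ gives $\sum_{z\in Q_i}w_{i,z}\le|U|(f_i^3+1)$. The events $z\in M_i$ are independent over all pairs $(i,z)$, and each has probability at most $\sum_{s\ge4}1/(2f_i^s)\le f_i^{-4}$.

The number of lost nodes of $U$ is at most $Z=\sum_{i<j}\sum_{z\in M_i}w_{i,z}$. We have
\[
\mathbb E[Z]\le|U|\sum_{i<j}\frac2{f_i}\le\frac{4|U|}k\le\frac{|U|}{12}.
\]
Applying~\eqref{eq:chernoff} to $Z/k$ yields $\mathbb P[Z\ge|U|/2]\le2^{-|U|/(2k)}\le2^{-k^2/4}\le e^{-\ell}$.
\end{proof}

\subsubsection{Proof of the Degree-drop Lemma}

\begin{proof}[Proof of Lemma~\ref{lem:drop}]
\textbf{Runtime.} Stages 1 and 3 take $O(m)$ rounds. In Stage~2, all sets $X_j$ are known after one round, and the levels then run for $O(K)$ rounds without interacting.

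\textbf{Independence.} Iteration $j$ of Stage~1 selects from $V_{j-1}$, which avoids the current $N[S_0]$. So $S_0$ is independent, and so is each $S_j\supseteq S_0$. For $i<j$, the set $S_i\setminus S_0$ is contained in $M_i$, while $S_j\setminus S_0$ avoids $N[M_i]$. Hence the union of the $S_j$ is independent. Stage~3 preserves this.

\textbf{Domination.} Every node lies in $V_m$, lies in $N[S_0]$, or is heavy at exactly one level. As $G[V_m]$ has maximum degree at most $k^3$, it suffices to cover the heavy nodes.

Let $v$ be heavy at level $j$. By Lemmas~\ref{lem:stage1} and~\ref{lem:stage2}, except with probability $2e^{-\ell}$, it is covered by $S_0$ or has at least $f_j^3/4$ neighbors in the initial set $X_j$. Assume the latter. Condition on Stage~1 and on the Stage~2 coins of all levels other than $j$. This fixes the initial set $X_j\subseteq V_{j-1}$, which induces a graph of maximum degree at most $f_{j-1}^3=f_j^{3K}$. It reveals nothing about the coins of level $j$ in Stages 2 and~3.

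Level $j$ now executes steps $3K,\dots,1$. Other levels enlarge its independent set only between steps $4$ and $3$, and after step $1$. The first enlargement happens before the coins of steps $3,2,1$ are tossed. So Lemma~\ref{lem:peel} applies with $a=f_j^3/4$ and $r=3K\le f_j/4$, and $v$ stays uncovered with probability at most $\exp(-f_j/(20\alpha))\le e^{-\ell}$.

\textbf{Error probability.} A union bound over all nodes gives a total of at most $3ne^{-\ell}$.
\end{proof}

\subsection{Small Degrees and the Clean-up Phase}\label{sec:clean}

For polylogarithmic degrees we follow~\cite{BMU25}: nodes whose degree fails to drop are put aside together with their neighbors, and are handled at the end. We use three known tools.

\begin{enumerate}
\item[(T1)] \emph{Shattering} (\cite[Lemma~2.3]{FG17}, following~\cite{BEPS16}). Let $H$ have at most $n$ nodes and maximum degree at most $d$. Suppose that each node joins a set $W$ with probability at most $d^{-c_1}$, and that this event depends only on the random bits within distance $c_2$ of the node. If $c_1>c_3+4c_2+2$, then with probability at least $1-n^{-c_3}$ all components of $H[W]$ have $O(d^{2c_2}\log n)$ nodes.
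\item[(T2)] Given an acyclic orientation with outdegree at most $a$, a proper $O(a^2)$-coloring can be computed deterministically in $O(\log^*n)$ rounds~\cite{BE10}.
\item[(T3)] Given a proper $C$-coloring, a $b$-ruling set can be computed deterministically in $O(b\,C^{1/b})$ rounds (\cite{SEW13}; see also~\cite[Theorem~1.6]{BBKO22}).
\end{enumerate}

\begin{lemma}\label{lem:small}
Let $\alpha$ be constant and let $G$ have maximum degree $\poly(\log n)$. For every integer $b\ge1$ and every $a$ above a sufficiently large constant, a $(b+1)$-ruling set can be computed w.h.p.\ in
\[
O\Big(\log\log\log n+\frac{\log\log n}{\log a}+b\,a^{2/b}\Big)
\]
rounds.
\end{lemma}

\begin{proof}
\textbf{Shattering.} Start with $R=V$, and let $d$ be the given degree bound. While $d$ exceeds a large constant $d_0$, perform the following iteration $i$ inside the graph $G[R]$. Execute steps $4,3,2,1$ of $\Peel$ with $f=d^{1/4}$, starting from $X=R$ and the empty independent set. Call the resulting independent set $P_i$. Let $W_i$ consist of the nodes $v\in R$ with $\deg_R(v)>d^{3/4}$ that $P_i$ does not cover. Delete the covered nodes and $N[W_i]$ from $R$, and replace $d$ by $d^{3/4}$.

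The maximum degree of $G[R]$ is always at most $d$, and there are $O(\log\log\log n)$ iterations of $O(1)$ rounds each. Condition on the earlier iterations. By Lemma~\ref{lem:peel}, a node joins $W_i$ with probability at most $\exp(-\sqrt d/(80\alpha))$. For any given constant $c_1$, this is below $d^{-c_1}$ if $d_0$ is large enough. By (T1), w.h.p.\ all components of all graphs $G[W_i]$ have $\poly(\log n)$ nodes.

Let $P=\bigcup_iP_i$, and let $W$ be the union of all $W_i$ and the final set $R$. The deletions ensure that $P$ is independent, that no edge joins $P$ to $W$, and that no edge joins two of the sets forming $W$. So each component of $G[W]$ has $\poly(\log n)$ nodes or maximum degree at most $d_0$.

\textbf{Clean-up.} Assume $a\ge\max\{d_0,4\alpha^2\}$. In each round, remove from $G[W]$ all nodes whose current degree is at most $a$. In every component, at most a fraction $2\alpha/a\le a^{-1/2}$ of the remaining nodes survives a round. Components of degree at most $d_0$ vanish at once. Hence all nodes are gone after $O(1+\log\log n/\log a)$ rounds. Orient each edge towards the endpoint removed later, breaking ties by identifier. This orientation is acyclic and has outdegree at most $a$. By (T2) and (T3), we obtain a $b$-ruling set $Z$ of $G[W]$ in $O(\log^*n+b\,a^{2/b})$ further rounds.

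The set $P\cup Z$ is independent. Every node is covered by $P$ or lies in $N[W]$, and in the latter case it is within distance $b+1$ of $Z$.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:trees} and Corollary~\ref{cor:beta}}\label{sec:proofs}

Write $L=\log\log n$ and $k=\lceil80\alpha\ell\rceil$.

\begin{proof}[Proof of Theorem~\ref{thm:trees}]
Let $K=\lceil\sqrt L\rceil$ and $m=\lceil L/\log K\rceil$. Then $K^m\ge\log n$, so $k^{3K^m}\ge n$. In $O(L/\log L)$ rounds, Lemma~\ref{lem:drop} yields an independent set $S$ such that the uncovered nodes induce a graph $G'$ of maximum degree $O(\log^3n)$. Lemma~\ref{lem:small} with $b=1$ and $a=\lceil L^{1/3}\rceil$ gives a $2$-ruling set $S'$ of $G'$ in $O(L/\log L)$ rounds. No node of $G'$ is adjacent to $S$, so $S\cup S'$ is a $2$-ruling set of $G$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:beta}]
For the lower bound, use~\eqref{eq:bbko} with $\Delta=\lceil L\rceil^{2\beta}$. Then $\tau\ge L$, and $\log_\Delta\log n=\Theta(L/(\beta\log L))$ is of larger order than $\beta$.

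For the upper bound, Theorem~\ref{thm:trees} lets us assume $\beta\ge4$. Let $m=\lceil\sqrt L\rceil$ and $k_j=k^{2^{m(m-j)}}$ for $0\le j\le m$, so that $k_0\ge n$. Put $U_0=V$, and let $U_j$ be the set of nodes of degree at most $k_j^3$ in $G[U_{j-1}]$. These sets are computed in $O(m)$ rounds.

The graph $G[U_{j-1}]$ has maximum degree at most $k_{j-1}^3=k_j^{3\cdot2^m}$. Apply Lemma~\ref{lem:drop} to it with parameters $(k_j,2,m)$, for all $j$ in parallel, and let $I_j$ be the resulting independent set. A node of $U_{j-1}\setminus U_j$ has more than $k_j^3$ neighbors in $U_{j-1}$. So w.h.p.\ $I_j$ covers it or one of its neighbors, and it is within distance $3$ of $I_j$.

Compute an MIS $S$ of $G[I_1\cup\dots\cup I_m]$ by processing the sets $I_j$ in turn. After $O(\sqrt L)$ rounds in total, every node outside $U_m$ is within distance $4$ of $S$. Finally, add to $S$ the $\beta$-ruling set of $G[U_m\setminus N[S]]$ given by Lemma~\ref{lem:small} with $b=\beta-1$ and $a=\lceil L^{\varepsilon\beta/2}\rceil$. The total runtime is
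\[
O\Big(\sqrt L+\frac{L}{\beta\log L}+\beta L^{4\varepsilon/3}\Big),
\]
and the middle term dominates because $\beta\le L^{1/2-\varepsilon}$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:trees} also holds with messages of $O(\log n)$ bits. In Stage~2, each of the $m\le\log n$ levels sends $O(1)$ bits per edge and round. All other steps exchange only flags, identifiers and colors.
\end{remark}

\section{Ruling Sets in General Graphs}

We turn to Theorem~\ref{thm:general}. All distances in this section refer to $G$, and all nodes keep forwarding messages until the end.

\begin{algorithm}[H]
\caption{Randomized $4$-ruling set for general graphs}\label{alg:general}
\begin{algorithmic}[1]
\State $S\gets\emptyset$, \ $U\gets V$, \ $Y\gets V$, \ $d\gets n$
\While{$d>(60\ell^2)^4$}
\State sample each node of $Y$ independently with probability $\ell/\sqrt d$
\State $C\gets$ the nodes of $Y$ that are sampled or have no sampled neighbor
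\State $S\gets S\cup\Select(C,6\ell\sqrt d)$
\State delete from $U$ all nodes within distance $4$ of $S$
\State each node of $U$ joins the cluster of some node of $C$ within distance $3$
\State each cluster picks a maximal subset of its members with pairwise distances at least $3$
\State $Y\gets$ the union of these subsets, \ $d\gets60\ell^2\sqrt d$
\EndWhile
\State \Return the union of $S$ and an MIS of $G[Y]$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:invariant}
W.h.p., the following hold at the start of Algorithm~\ref{alg:general} and after every iteration.
\begin{enumerate}
\item[(a)] $S$ is independent, and $U$ is the set of nodes at distance more than $4$ from $S$.
\item[(b)] $Y\subseteq U$, and every node of $U$ is within distance $2$ of $Y$.
\item[(c)] $G[Y]$ has maximum degree at most $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
All three hold at the start. Assume that they hold before an iteration, and let $d$ denote the value at that time.

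\textbf{Property (a).} The new nodes of $S$ are independent and lie in $C\subseteq U$. So they are not adjacent to the old ones.

\textbf{Property (b).} Every node of the old set $Y$ lies in $N[C]$. Hence every node of $U$ finds a cluster. By maximality, it is within distance $2$ of the subset picked by its cluster.

\textbf{Property (c).} We first bound the degrees in $G[C]$. A node with more than $\sqrt d$ neighbors in $Y$ has no sampled neighbor with probability at most $e^{-\ell}$. By~\eqref{eq:chernoff}, a node of $Y$ has more than $6\ell\sqrt d$ sampled neighbors with probability at most $e^{-\ell}$. Assume that none of these events occurs. No edge joins a sampled node to an unsampled node of $C$, so $G[C]$ has maximum degree at most $6\ell\sqrt d$.

By Lemma~\ref{lem:hit}, a node with at least $60\ell^2\sqrt d$ nodes of $C$ within distance $4$ stays in $U$ with probability at most $e^{-\ell}$. Assume that no such node stays. Let $y$ belong to the new set $Y$. Its neighbors in the new set $Y$ are pairwise within distance $2$, so they lie in different clusters. The centers of these clusters are distinct nodes of $C$ within distance $4$ of $y$. Since $y\in U$, there are fewer than $60\ell^2\sqrt d$ of them.
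\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
\textbf{Runtime.} An iteration takes $O(1)$ rounds, because a center can compute the subset of its cluster from a ball of constant radius. Inside the loop we have $60\ell^2\sqrt d\le d^{3/4}$, so there are $O(\log\log n)$ iterations. Afterwards, $G[Y]$ has maximum degree $O(\log^8n)$. On such a graph, Ghaffari's algorithm~\cite{Gha16} with the deterministic finishing step of~\cite{GG24} computes an MIS w.h.p.\ in $\widetilde O(\log^{5/3}\log n)$ rounds.

\textbf{Independence and domination.} By Lemma~\ref{lem:invariant}, this MIS is not adjacent to $S$. Every node of $U$ is within distance $3$ of it, and every other node is within distance $4$ of $S$.
\end{proof}

\section{A Lower Bound for 2-Ruling Sets in General Graphs}

It remains to prove Theorem~\ref{thm:lower}. We describe graphs by auxiliary trees, called frames, and we describe an algorithm by the probabilities with which it selects nodes.

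\subsection{Frames, Views and Rules}

\begin{definition}
An \emph{$(N,k)$-frame} is a finite or countable tree whose edges are directed from \emph{child} to \emph{parent}. Its elements are \emph{blocks} and \emph{links}, subject to the following conditions.
\begin{itemize}
\item Each block has a height in $\{0,\dots,N\}$. A block of height $h\ge1$ has exactly two children, both blocks of height $h-1$. A block of height $0$ has no children and is called an \emph{atom}.
\item Each link has no parent and has between $1$ and $k$ children, all blocks of the same height.
\item Among the parents of a block there are at most one block and at most two links.
\end{itemize}
The graph $G(F)$ of a frame $F$ has the atoms as its nodes. Two atoms are adjacent if they have a common ancestor.
\end{definition}

Deleting the links leaves complete binary trees, which we call \emph{towers}. The atoms below any one element form a clique of $G(F)$; an atom counts as lying below itself. The maximum degree of $G(F)$ is at most $2^N+\sum_{h=0}^N2k2^h\le5k2^N$.

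\paragraph{Views.}
A step from a child to a parent is an \emph{up step}, and the reverse is a \emph{down step}. An \emph{ascent} of a walk is a maximal run of up steps. Let $\rho(x,z)$ be the number of ascents of the path from $x$ to $z$. Deleting steps from a sequence never increases its number of ascents. Hence every walk from $x$ to $z$ has at least $\rho(x,z)$ ascents, and atoms $x,y$ are at distance at least $\rho(x,y)$ in $G(F)$.

The \emph{$t$-view} of an atom $x$ is the subtree $\{z:\rho(x,z)\le t\}$ with root $x$. We consider it up to isomorphisms that preserve the root, the directions, the types and the heights. It determines the ball of radius $t$ around $x$ in $G(F)$.

\paragraph{Rules.}
A \emph{$t$-rule on $(N,k)$-frames} assigns a number $p(F,x)\ge0$ to each atom $x$ of each such frame $F$, subject to two conditions. First, $p(F,x)$ depends only on the $t$-view of $x$. Second, every element has \emph{mass} at most $1$, where its mass is the sum of $p(F,x)$ over the atoms $x$ below it. A $t$-rule is also a $t'$-rule for $t'\ge t$, and it restricts to frames with smaller parameters. We write
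\[
\mu^p_\beta(F,v)=\sum_{\text{atoms }x:\ \rho(v,x)\le\beta}p(F,x).
\]
We will use the following consequence of the two conditions.
\begin{quote}
\emph{Symmetry bound.} Suppose that $s$ blocks lie below a common element and that automorphisms of the frame map each of them to every other. Then each has mass at most $1/s$.
\end{quote}
A $0$-rule is constant. By considering a single link with $k$ atoms, we see that a $0$-rule on $(0,k)$-frames is at most $1/k$.

Theorem~\ref{thm:lower} will follow from the next lemma, which we prove in Section~\ref{sec:hard}.

\begin{lemma}\label{lem:hard}
Let $t$ be a sufficiently large power of two. There are $N$ and $k$ with $N+\log k=O(t^4\log t)$, an $(N,k)$-frame $F$, and an atom $v$ such that $\mu^p_2(F,v)\le18/t^3$ for every $t$-rule $p$ on $(N,k)$-frames.
\end{lemma}

\subsection{Substitution and Padding}

Let $R$ be a frame with a distinguished block $b$ of height $h$. For a frame $H$, define $H[R]$ as follows. Raise all heights in $H$ by $h$, and identify each former atom of $H$ with the block $b$ of its own copy of $R$.

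\begin{lemma}[Substitution]\label{lem:subst}
Suppose that $H[R]$ is an $(N,k)$-frame for every $(N',k')$-frame $H$, and let $p$ be a $t$-rule on $(N,k)$-frames. Let $q(H,y)$ be the mass of $y$ in $H[R]$ under $p$. Then $q$ is a $t$-rule on $(N',k')$-frames.
\end{lemma}

\begin{proof}
The mass of an element of $H$ under $q$ equals its mass in $H[R]$ under $p$, so it is at most $1$. Let $x$ be an atom of $H[R]$ below $y$. Every path from $x$ into $H$ passes through $y$. Hence the $t$-view of $x$ lies in the subtree formed by the $t$-view of $y$ in $H$ and the copies of $R$ at its atoms. This subtree depends only on the $t$-view of $y$, and therefore so does $q(H,y)$.
\end{proof}

\paragraph{Completion.}
Fix $N$ and $k$. The \emph{completion} $F^+$ of an $(N,k)$-frame $F$ is built in two steps.
\begin{enumerate}
\item Extend every tower to height $N$. To do so, repeatedly give its top block a new parent block, whose other child is the top of a new complete binary tree. Each such other child is a \emph{sibling port}. The blocks of $F$ and the new parent blocks are \emph{inner} blocks.
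\item Give each inner block new links until it has two. Then fill each link up to $k$ children with the tops of new complete binary trees. These tops are \emph{partner ports}.
\end{enumerate}
In $F^+$, each port and each block below a port has exactly one parent. A path from an atom of $F$, or from another port, therefore reaches a port by a down step.

\paragraph{Gadgets.}
A \emph{gadget} is a frame $H$ with a root atom $r$. A \emph{padding} $\Phi$ of $(N,k)$-frames is specified by one gadget for each type and height of port, chosen independently of $F$. Gadgets for sibling ports may only contain blocks of height $0$. In gadgets for partner ports, each atom may have at most one link.

The frame $\Phi(F)$ is built from a \emph{central} copy of $F^+$, all of whose ports are \emph{open}. We treat each open port $b$ as follows. Take a new copy of its gadget $(H,r)$, raise it to the height of $b$, and identify $r$ with $b$. For every other atom $y$ of $H$, take a new copy of $F^+$ and identify $y$ with the port that corresponds to $b$ in this copy. The remaining ports of the new copies become open. Repeating this indefinitely gives $\Phi(F)$. The restrictions on the gadgets ensure that it is a frame.

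For every port $b$ of the central copy, the branches at the atoms of its gadget $H$ are all isomorphic. That is,
\begin{equation}\label{eq:decomp}
\Phi(F)=H[R_b],
\end{equation}
where $R_b$ consists of $F^+$ and everything attached at its ports other than $b$.

\begin{lemma}[Padding]\label{lem:pad}
Let $\Phi$ be a padding that maps $(N,k)$-frames to $(N',k')$-frames, and let $p$ be a $(t+1)$-rule on $(N',k')$-frames. Then $p'(F,x)=p(\Phi(F),x)$, with $x$ taken in the central copy, is a $t$-rule on $(N,k)$-frames.
\end{lemma}

\begin{proof}
Masses are at most $1$ because $F$ is a subtree of $\Phi(F)$. We show in three steps that the $t$-view $Q$ of $x$ in $F$ determines its $(t+1)$-view in $\Phi(F)$. Call a block $z$ a \emph{boundary} block if $\rho(x,z)=t$ and the path from $x$ to $z$ does not end with an up step. A path from $x$ can leave the $t$-view only by an up step from a boundary block.

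\textbf{Step 1: $Q$ determines the $t$-view $Q^+$ of $x$ in $F^+$, including which elements are ports.}
Each component of $F^+\setminus F$ supplies one missing neighbor of an element of $F$: a parent block, a link, or a child of a link. Its shape depends only on the kind of missing neighbor and on the height. From the moment a path enters the component, no up step follows a down step. So the component lies entirely in $Q^+$ if it is attached to a non-boundary element of $Q$, and it is disjoint from $Q^+$ otherwise. All neighbors in $F$ of a non-boundary element of $Q$ belong to $Q$. Hence $Q$ shows which components are attached there.

\textbf{Step 2: $Q$ determines the $(t+1)$-view $P$ of $x$ in $F^+$.}
We obtain $P$ from $Q^+$ as follows. At each boundary block $z$, and for each parent of $z$ outside $Q^+$, add everything reachable through that parent by up steps followed by down steps. If $z\notin F$, then $z$ is a port or lies below one, and it has no such parent. If $z\in F$, then $z$ is inner. In $F^+$, every inner block has exactly two links, each with exactly $k$ children, and it has an inner parent block unless its height is $N$. The descendants of any block form a complete binary tree. So the part added at $z$ depends only on the height of $z$ and on the type of the parent, if any, through which $z$ was reached.

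\textbf{Step 3: $Q$ determines the $(t+1)$-view of $x$ in $\Phi(F)$.}
Mark the ports of $P$ that lie in $Q^+$. Carry out the construction of $\Phi(F)$ with $P$ in place of $F^+$, opening only marked ports. The result is a subtree $\Psi$ of $\Phi(F)$ that is determined by $Q$. It suffices to show that every path in $\Phi(F)$ from $x$ with at most $t+1$ ascents stays in $\Psi$.

Take a prefix of such a path, delete its steps inside gadgets, and map all copies of $F^+$ onto the central one. Since the atoms of one gadget are copies of the same port, we obtain a walk from $x$ in $F^+$. It has at most as many ascents as the prefix. So in each copy of $F^+$, the path visits only elements of $P$. Whenever the path enters a gadget, it has just reached a port by a down step, and it now starts a new ascent. The prefix ending at this port therefore has at most $t$ ascents, so the port is marked.
\end{proof}

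\paragraph{The mass added by a padding.}
Let $p$ and $p'$ be as in Lemma~\ref{lem:pad}. For a port $b$ of the central copy with gadget $(H,r)$, let $\nu_0(b)$ be the mass of $b$ in $\Phi(F)$. Let $\nu_1(b)$ be the total mass in $\Phi(F)$ of the former atoms $y$ of $H$ with $\rho(r,y)\le1$.

Fix an atom $v$ of $F$. The path from $v$ to any atom outside $F$ reaches a central port $b$ by a down step, and $\rho(v,b)\ge1$. From there it either descends to an atom below $b$ or starts a new ascent into the gadget. Hence $\mu_0^p(\Phi(F),v)=\mu_0^{p'}(F,v)$, and
\begin{align}
\mu^p_1(\Phi(F),v)&\le\mu^{p'}_1(F,v)+\sum_{\rho(v,b)=1}\nu_0(b),\label{eq:mu1}\\
\mu^p_2(\Phi(F),v)&\le\mu^{p'}_2(F,v)+\sum_{\rho(v,b)=1}\nu_1(b)+\sum_{\rho(v,b)=2}\nu_0(b),\label{eq:mu2}
\end{align}
where the sums run over central ports.

\begin{lemma}\label{lem:count}
Let $v$ be an atom of an $(N,k)$-frame $F$, and let $D=2(N+1)k$.
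\begin{enumerate}
\item[(a)] Among the ports $b$ of $F^+$ with $\rho(v,b)=1$, at most $N$ are sibling ports and at most $D$ are partner ports.
\item[(b)] Among those with $\rho(v,b)=2$, at most $DN$ are sibling ports, and at most $2kD\,2^{N-h}$ are partner ports of height $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
The parent of a port is a link or a new inner block. In both cases, the path from $v$ reaches it by an up step. So the ports in (a) are children of ancestors of $v$. These ancestors are $N$ blocks and $2(N+1)$ links, which proves (a).

For a port in (b), the second ascent starts at a block $z$ with $\rho(v,z)=1$. It ends at the parent of the port, which lies in the tower of $z$ or is a link of a block of that tower. This tower contains $v$ or a child of one of the links above $v$, so there are at most $1+2(N+1)(k-1)\le D$ choices for it. A tower contains at most $N$ sibling ports and at most $2^{N-h}$ blocks of height $h$. The links of each block have at most $2k$ children in total.
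\end{proof}

\subsection{Two Gadgets}

In both gadgets, the root is unlikely to be selected or to have a selected neighbor. The first uses only height $0$ but needs large links. It is a recursive form of the construction in~\cite{KMW16}. The second uses height instead, and its bound is close to $1/k$ although its links have size at most $k$.

\begin{lemma}[Flat gadget]\label{lem:flat}
For positive integers $t,k,g$, there is a $(0,kg^t)$-frame $H$ with an atom $r$ such that every $t$-rule $p$ on $(0,kg^t)$-frames satisfies $\mu^p_0(H,r)\le1/k$ and $\mu^p_1(H,r)\le1/k+2t/g$.
\end{lemma}

\begin{proof}
Let $H_0$ be a single atom $r$. Obtain $H_{i+1}$ from $H_i$ by the padding of $(0,kg^i)$-frames whose partner gadget is one link with $kg^{i+1}$ atoms. There are no sibling ports. We claim that every $i$-rule on $(0,kg^i)$-frames has $\mu_0(H_i,r)\le1/k$ and $\mu_1(H_i,r)\le1/k+2i/g$.

We have already seen this for $i=0$. In the step from $i$ to $i+1$, each port has $\nu_0\le1/(kg^{i+1})$, by~\eqref{eq:decomp} and the symmetry bound. By Lemma~\ref{lem:count}(a), the sum in~\eqref{eq:mu1} is at most $2/g$. The claim follows from Lemma~\ref{lem:pad}. Take $H=H_t$.
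\end{proof}

\begin{lemma}[Tall gadget]\label{lem:tall}
Let $t\ge1$, let $k\ge2$ be a power of two, and let $w=2\log k$. There is a $(tw,k)$-frame $H$ with an atom $r$ such that every $t$-rule $p$ on $(tw,k)$-frames satisfies $\mu^p_1(H,r)\le4t^2w/k$.
\end{lemma}

\begin{proof}
Let $H_0$ be a single atom $r$. Obtain $H_{i+1}$ from $H_i$ by the following padding of $(iw,k)$-frames. The sibling gadget is one link with $k$ atoms, and the partner gadget is one tower of height $w$. This padding produces $((i+1)w,k)$-frames.

By~\eqref{eq:decomp} and the symmetry bound, sibling ports have $\nu_0\le1/k$ and partner ports have $\nu_0\le2^{-w}=1/k^2$. For $i<t$, Lemma~\ref{lem:count}(a) bounds the sum in~\eqref{eq:mu1} by
\[
\frac{iw}k+\frac{2(iw+1)k}{k^2}\le\frac{3tw}k.
\]
By induction with Lemma~\ref{lem:pad}, every $i$-rule on $(iw,k)$-frames has $\mu_1(H_i,r)\le(1+3itw)/k$ for $i\le t$. Take $H=H_t$.
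\end{proof}

\subsection{Proofs of Lemma~\ref{lem:hard} and Theorem~\ref{thm:lower}}\label{sec:hard}

\begin{proof}[Proof of Lemma~\ref{lem:hard}]
\textbf{Parameters.} Let $\lambda=t^5$, $N_0=0$ and $k_0=\lambda$. For $0\le i<t$ put
\[
\kappa_i=k_i\lambda^3,\qquad w_i=2\log\kappa_i,\qquad k_{i+1}=\kappa_i\lambda^{2t},\qquad N_{i+1}=N_i+(t+1)w_i.
\]
Then $\log k_t$ and all $w_i$ are $O(t^2\log t)$, and $N_t=O(t^4\log t)$. For large $t$ we therefore have $N_i+1\le\lambda$ and $tw_i\le\lambda$ for all $i$.

\textbf{The paddings.} Define a padding $\Phi_i$ of $(N_i,k_i)$-frames by the following gadgets.
\begin{itemize}
\item A sibling port gets the flat gadget with parameters $(t,\kappa_i,\lambda^2)$. This is a $(0,k_{i+1})$-frame.
\item A partner port of height $h$ gets $H[B]$. Here $(H,r)$ is the tall gadget with parameters $(t,\kappa_i)$, and $B$ is one tower of height $N_i-h+w_i$ with its top block distinguished. The root is any atom below $r$.
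\end{itemize}
The atoms of a partner gadget have no links. After being raised by $h$, the gadget has height at most $N_i+w_i+tw_i$. So $\Phi_i$ produces $(N_{i+1},k_{i+1})$-frames.

Let $F_0$ be a single atom $v$, and let $F_{i+1}=\Phi_i(F_i)$. We show by induction that every $i$-rule on $(N_i,k_i)$-frames satisfies
\begin{equation}\label{eq:induction}
\mu_2(F_i,v)\le(1+17it)/\lambda.
\end{equation}
This holds for $i=0$, and the case $i=t$ proves the lemma. Let $i<t$, and let $p$ be an $(i+1)$-rule on $(N_{i+1},k_{i+1})$-frames. In particular, $p$ is a $t$-rule.

\textbf{Sibling ports.} A sibling port $b$ has no link in $R_b$. So $H'[R_b]$ is an $(N_{i+1},k_{i+1})$-frame for every $(0,k_{i+1})$-frame $H'$. Lemma~\ref{lem:subst} turns $p$ into a $t$-rule on $(0,k_{i+1})$-frames. By~\eqref{eq:decomp} and Lemma~\ref{lem:flat},
\[
\nu_0(b)\le\frac1{k_i\lambda^3},\qquad\nu_1(b)\le\frac1{k_i\lambda^3}+\frac{2t}{\lambda^2}\le\frac{3t}{\lambda^2}.
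\]

\textbf{Partner ports.} Let $b$ be a partner port of height $h$. By~\eqref{eq:decomp} we have $F_{i+1}=H[R']$, where $R'=B[R_b]$ and the distinguished block of $R'$ is the top of $B$. This block has height $N_i+w_i$ and has no parents in $R'$. So $H'[R']$ is an $(N_{i+1},k_{i+1})$-frame for every $(tw_i,\kappa_i)$-frame $H'$. Lemma~\ref{lem:subst} turns $p$ into a $t$-rule $q$ on $(tw_i,\kappa_i)$-frames, and $\nu_1(b)=\mu_1^q(H,r)$. We bound this by Lemma~\ref{lem:tall}. For $\nu_0(b)$, we apply the symmetry bound to the $2^{N_i-h+w_i}$ copies of $b$ below the top of $B$. This gives
\[
\nu_0(b)\le\frac{2^{h-N_i}}{k_i^2\lambda^6},\qquad\nu_1(b)\le\frac{4t^2w_i}{k_i\lambda^3}\le\frac{4t}{k_i\lambda^2}.
\]

\textbf{Summing up.} Apply Lemma~\ref{lem:count}, where $D\le2\lambda k_i$. The two sums in~\eqref{eq:mu2} add up to at most
\[
\lambda\cdot\frac{3t}{\lambda^2}
+2\lambda k_i\cdot\frac{4t}{k_i\lambda^2}
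+2\lambda^2k_i\cdot\frac1{k_i\lambda^3}
+\sum_{h=0}^{N_i}4\lambda k_i^2\,2^{N_i-h}\cdot\frac{2^{h-N_i}}{k_i^2\lambda^6}
\ \le\ \frac{11t+6}\lambda\ \le\ \frac{17t}\lambda.
\]
By Lemma~\ref{lem:pad}, the induction hypothesis applies to $p'$. Hence~\eqref{eq:induction} holds for $i+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For $F$ and $v$ as in Lemma~\ref{lem:hard}, the graph $G(F)$ has maximum degree $2^{O(t^4\log t)}$. Its ball of radius $t+2$ around $v$ therefore has $2^{O(t^5\log t)}$ nodes. So we can choose a power of two $t$, of the order stated in the theorem, for which the degree is at most $\Delta$ and the ball has at most $n$ nodes. We may assume that $t$ is large. Let $G$ be the graph induced by this ball, filled up to $n$ nodes with isolated nodes. Suppose that an algorithm $\mathcal A$ as in the theorem takes at most $t-2$ rounds. Then the output of a node is determined by its ball of radius $t-1$, including identifiers and random bits.

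We derive a rule from $\mathcal A$. In the graph of any $(N,k)$-frame, let every atom draw random bits and a uniform identifier from $\{1,\dots,n^3\}$. An atom is a \emph{candidate} if its labeled ball of radius $t-1$ occurs in some legal input and $\mathcal A$ puts the center of this ball into the ruling set. It is \emph{selected} if it is a candidate and none of its neighbors is. Let $p$ be the probability of being selected. It depends only on the ball of radius $t$, and a clique never contains two selected atoms. So $p$ is a $t$-rule.

Now run this experiment on $G$. Nodes within distance $2$ of $v$ have the same balls of radius $t$ in $G$ as in $G(F)$. With probability at least $(1-1/n)/2\ge1/4$, the identifiers are distinct and $\mathcal A$ outputs a $2$-ruling set. In that case, some node within distance $2$ of $v$ is selected. A union bound gives
\[
1/4\le\mu^p_2(F,v)\le18/t^3,
\]
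which is false for large $t$.
\end{proof}

\end{document}
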